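\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem*{expl}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\widetilde}
\newcommand{\cN}{\mathcal N}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Automorphisms of spherical and affine Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We complete the determination of the automorphism groups of irreducible spherical and affine Artin groups. In types $E_6$, $E_7$, $E_8$, $H_3$, $H_4$, $\wt B_d$, $\wt D_d$, $\wt E_6$, $\wt E_7$, $\wt E_8$, $\wt F_4$ and $\wt G_2$, the outer automorphism group is generated by the graph automorphisms and the global inversion. In type $F_4$ it is $D_\infty\times C_2$. The main tool is a theorem saying that the Burau representation detects abelian subgroups of maximal rank, provided that they avoid the conjugates of powers of the Coxeter element.

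\smallskip\noindent
\textbf{2020 Mathematics Subject Classification} Primary: 20F36; Secondary: 20F28, 20F55, 20E42.

\smallskip\noindent
\textbf{Keywords} Artin groups, automorphism groups, Burau representation, noncrossing partitions, Euclidean buildings.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a Coxeter graph with finite vertex set $S$ and labels $m_{st}$. Its \emph{Artin group} $A[\Gamma]$ has a generator $\sigma_s$ for each $s\in S$, and a relation $\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m_{st}$ letters on each side, whenever $m_{st}<\infty$. Killing the squares of the generators gives the \emph{Coxeter group} $W[\Gamma]$, and the kernel of this quotient map is the \emph{pure Artin group} $P[\Gamma]$. A connected graph $\Gamma$ is \emph{spherical} if $W[\Gamma]$ is finite, and \emph{affine} if $W[\Gamma]$ is a cocompact Euclidean reflection group.

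Every Artin group has inner automorphisms, \emph{graph automorphisms} induced by the symmetries of $\Gamma$, and the \emph{global inversion} $\iota\colon\sigma_s\mapsto\sigma_s^{-1}$. Products of the last two kinds are \emph{length-preserving} in the terminology of Soroko~\cite{Sor26}. A basic problem is to decide when these automorphisms generate $\Aut(A[\Gamma])$. They do for large-type free-of-infinity Artin groups of rank at least $3$~\cite{Vas25}. For Coxeter groups, generators of the automorphism group are now known in all cases~\cite{Fio26}.

Among spherical and affine Artin groups, $\Aut(A[\Gamma])$ has been computed in these cases:
\begin{itemize}
\item the braid groups $A[A_d]$, by Dyer and Grossman~\cite{DG81};
\item the dihedral types $I_2(m)$, by Gilbert, Howie, Metaftsis and Raptis~\cite{GHMR00};
\item the types $B_d$, $\wt A_d$ and $\wt C_d$, by Charney and Crisp~\cite{CC05} (the group $A[\wt A_1]$ is free);
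\item type $D_4$ by Soroko~\cite{Sor21}, type $D_d$ with $d\ge6$ by Castel and Paris~\cite{CP25}, and type $D_5$ by Paris and Soroko~\cite{PaS26}.
\end{itemize}
The higher rank groups on this list are closely related to mapping class groups of surfaces. To our knowledge, the problem has remained open for the six other spherical types and for all other affine types. In the spherical case, Franco and Paris~\cite{FP06} proved that $P[\Gamma]$ is characteristic. For the remaining affine types even this is posed as a question in~\cite[Question~1]{Sor26}.

We settle all the remaining cases by one argument.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a connected spherical or affine Coxeter graph with at least three vertices, not of type $B_d$, $\wt A_d$ or $\wt C_d$. If $\Gamma\ne F_4$, then $\Aut(A[\Gamma])$ is generated by the inner automorphisms, the graph automorphisms and $\iota$. If $\Gamma=F_4$, it is generated by these and the automorphism $\tau$ below.
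\end{thm}

\begin{expl}
Number the generators of $A[F_4]$ along the path. The Garside element $\Delta=(\sigma_1\sigma_2\sigma_3\sigma_4)^6$ is central, so the formulas $\tau(\sigma_i)=\sigma_i\Delta$ for $i=1,2$ and $\tau(\sigma_i)=\sigma_i\Delta^{-1}$ for $i=3,4$ define an endomorphism. It fixes $\Delta$, and is therefore an automorphism. It has infinite order on the abelianization.
\end{expl}

The types excluded from Theorem~\ref{thm:main} are those treated in~\cite{CC05}, so the automorphism group of every irreducible spherical or affine Artin group is now known. In types $A_d$ and $D_d$ we obtain a new proof of the results listed above. The new cases are as follows.

\begin{corl}\label{cor:out}
\leavevmode
\begin{enumerate}
\item If $\Gamma$ is $E_6$, $E_7$, $E_8$, $H_3$ or $H_4$, then $\Out(A[\Gamma])\cong C_2$.
\item $\Out(A[F_4])\cong D_\infty\times C_2$.
\item If $\Gamma$ is $\wt B_d$ $(d\ge3)$, $\wt D_d$ $(d\ge4)$, $\wt E_6$, $\wt E_7$, $\wt E_8$, $\wt F_4$ or $\wt G_2$, then $\Out(A[\Gamma])\cong\Aut(\Gamma)\times C_2$.
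\end{enumerate}
\end{corl}

\begin{corl}\label{cor:pure}
For the graphs in Corollary~\ref{cor:out}(3), every outer automorphism of $A[\Gamma]$ has a length-preserving representative, and $P[\Gamma]$ is characteristic.
\end{corl}

Corollary~\ref{cor:pure} answers the affine part of~\cite[Question~1]{Sor26}. It also shows that these groups satisfy the criterion for property $R_\infty$ given in~\cite[Corollary~2]{Sor26}.

In our proof, the following result takes the place of surface topology. Put $n=|S|$, let $\delta\in A[\Gamma]$ be the product of the $n$ generators, and let $\rho\colon A[\Gamma]\to\GL_n(\R[q^{\pm1}])$ be the Burau representation. Precise conventions are given in Section~\ref{sec:prelim}. We call a subgroup $H\le A[\Gamma]$ \emph{flat} if $H\cong\Z^{n-1}$ and no nontrivial element of $H$ is conjugate to a power of $\delta$.

\begin{thm}\label{thm:flat}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, and let $H\le A[\Gamma]$ be flat. Then $\rho(H)$ is diagonalizable over $\R((q))$, and the $q$-adic valuations of the diagonal entries embed $H$ in $\Z^n/\Z(1,\dots,1)$.
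\end{thm}

The Burau representation is not faithful in general. Theorem~\ref{thm:flat} holds because a complex on which $A[\Gamma]$ acts maps locally injectively to a Euclidean building of the same dimension. We use the theorem twice: first to show that automorphisms essentially preserve $\rho$, and then to show that $\rho$ determines them.

Several ingredients have precedents. The complex is the dual version of Bestvina's normal form complex~\cite{Bst99,CMW04}. Noncrossing partitions are represented by subspaces in~\cite{BW02} and, using the Euler form, in~\cite{HK16}. Burau matrices are compared with dual normal forms of braids in~\cite{CI17}, and their action on a building is used in~\cite{WZ15}. The idea of studying flats through supports of top-dimensional cycles comes from~\cite{BKS16}.

\section{Preliminaries}\label{sec:prelim}

From now on $\Gamma$ is as in Theorem~\ref{thm:main}. In particular, it is a tree with $n\ge3$ vertices. We write $A$, $W$, $P$ for the associated groups, $\pi\colon A\to W$ for the quotient map, and $\deg\colon A\to\Z$ for the exponent sum. The generators form two conjugacy classes in types $F_4$, $\wt B_d$, $\wt F_4$, $\wt G_2$, and one class otherwise. Every class contains a leaf of $\Gamma$, and the classes form a basis of $A^{\rm ab}$.

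We view $W$ as a subgroup of $\GL(V)$, where $V$ is the real vector space with basis the simple roots $\alpha_s$. For $X\subseteq S$, let $V_X$ be the span of the $\alpha_s$ with $s\in X$. Let $T$ be the set of reflections of $W$. Number $S=\{s_1,\dots,s_n\}$ so that one color class of the tree comes first, and put $c=s_1\cdots s_n$ and $\delta=\sigma_{s_1}\cdots\sigma_{s_n}$. The centralizer of $c$ in $W$ is $\langle c\rangle$; see~\cite{HW22}.

In the affine case, $c$ has infinite order, and $A$ is torsion-free with trivial center~\cite{MS17}. In the spherical case, $A$ is torsion-free, $\Delta^2$ is a power of $\delta$, and $Z(A)$ is generated by $\Delta$ if $-1\in W$ and by $\Delta^2$ otherwise~\cite{BS72}.

\begin{lem}\label{lem:periodic}
If $\pi(g)=\pm1$ and $g^j$ is conjugate to a power of $\delta$ for some $j\ne0$, then $g\in Z(A)$.
\end{lem}

\begin{proof}
In the affine case $g^j=1$, since $c$ has infinite order, so $g=1$. In the spherical case $g$ has finite order in $\pi^{-1}(\{\pm1\})/Z(A)\cong P/\langle\Delta^2\rangle$. The complexified hyperplane complement is the product of $\mathbb C^*$ and its projectivization. Hence $P/\langle\Delta^2\rangle$ is a direct factor of $P$, and is torsion-free.
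\end{proof}

\subsection{The Burau representation}
We begin with an elementary criterion. Let $G=(G_{st})$ be an $S\times S$ matrix over a field, with $G_{st}=0$ for distinct nonadjacent $s,t$. Define linear maps $r_s$ on a space with basis $(e_t)$ by $r_s(e_t)=e_t-G_{st}e_s$. Then
\begin{equation}\label{eq:irr}
\text{the $r_s$ act absolutely irreducibly}\iff \det G\ne0\text{ and }G_{st}G_{ts}\ne0\text{ for all edges }\{s,t\}.
\end{equation}
Indeed, $\ker G$ is invariant, and an invariant subspace not contained in $\ker G$ contains some $e_s$. If $G_{st}=0$ for an edge, then the basis vectors on one side of that edge span an invariant subspace.

Put $R=\R[q^{\pm1}]$. Define a bilinear form $\langle\cdot,\cdot\rangle$ on $V$ by letting $\langle\alpha_{s_i},\alpha_{s_j}\rangle$ be $-2\cos(\pi/m_{s_is_j})$ for $i<j$, $1$ for $i=j$, and $0$ for $i>j$. Let $E$ be its matrix. For $x,y\in V$ put
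\[
(x,y)=\langle x,y\rangle+q\langle y,x\rangle .
\]
We extend $\langle\cdot,\cdot\rangle$ bilinearly to $\R(q)\otimes V$. We extend $(\cdot,\cdot)$ linearly in the second variable, and semilinearly in the first for the involution $\bar q=q^{-1}$. For a root $\beta$, the map $r_\beta(x)=x-(\beta,x)\beta$ has determinant $-q$ and preserves $(\cdot,\cdot)$. The \emph{Burau representation} is defined by $\rho(\sigma_s)=r_{\alpha_s}$; see~\cite{Squ88}. At $q=1$ it specializes to $\pi$. By~\eqref{eq:irr} it is absolutely irreducible over $\R(q)$. We put
\[
K=\{g\in A\mid \rho(g)\text{ is scalar}\}.
\]

\subsection{Nested sets}
A \emph{tube} is a nonempty connected proper subset of $S$. Two tubes are \emph{compatible} if one contains the other, or if they are disjoint and not joined by an edge. By a \emph{nested set} we always mean a maximal family of pairwise compatible tubes. Nested sets are the vertices of a simple polytope of dimension $n-1$~\cite{CD06}. Thus a nested set $\cN$ has $n-1$ members, and each $X\in\cN$ can be exchanged for a unique other tube $X'$, which is incompatible with $X$. Any two nested sets are connected by such \emph{flips}.

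Every tube $X$ is spherical. Let $z_X$ be the positive generator of the center of $\langle\sigma_s\mid s\in X\rangle$, so that $z_{\{s\}}=\sigma_s$. The group $H_\cN=\langle z_X\mid X\in\cN\rangle$ is abelian. For $h=\prod z_X^{k_X}$, let $\supp h$ be the union of the tubes with $k_X\ne0$. Its connected components belong to $\cN$.

\begin{lem}\label{lem:tubes}
\leavevmode
\begin{enumerate}
\item The group $H_\cN$ is free abelian on the $z_X$, it meets $Z(A)$ trivially, and it is flat.
\item If $h\in H_\cN$ and $h'\in H_{\cN'}$ have conjugate nontrivial powers, then $W_{\supp h}$ and $W_{\supp h'}$ are conjugate in $W$.
\item If $X$ and $X'$ are incompatible tubes, then $z_X$ and $z_{X'}$ do not commute.
\end{enumerate}
\end{lem}

\begin{proof}
We use Tits' homomorphism $A\to\Z[T]\rtimes W$, $\sigma_s\mapsto(s,s)$. It sends $z_X^2$ to a positive multiple of $\sum_{t\in T\cap W_X}t$. In the spherical case we also allow $X=S$ as a factor of $h=\prod z_X^{k_X}$.

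Let $X$ be maximal with $k_X\ne0$. Some $b\in X$ lies in no smaller member of $\cN$. Every reflection of $W_X$ whose root involves $\alpha_b$ has nonzero coefficient in the image of $h^2$. These roots span $V_X$, since $X$ is connected. Hence the roots of the reflections occurring in the image of $h^2$ span $V_{\supp h}$. This proves (2) and the first two assertions of (1). Flatness follows: in the spherical case $\delta$ has a central power, and in the affine case $\pi(H_\cN)$ is finite.

For (3), note that $\rho(z_X)$ is a scalar different from $1$ on $\R(q)\otimes V_X$, and is the identity on the orthogonal complement. So $\rho(z_X)-1$ is a nonzero multiple of the orthogonal projection $p_X$. Choose $y\in X'\setminus X$ adjacent to $X$. The vector $p_X(\alpha_y)$ involves every $\alpha_s$ with $s\in X$. This can be checked at $q=1$, where the inverse of the Gram matrix of $X$ has positive entries. As $X\not\subseteq X'$, the map $p_X$ does not preserve the image of $p_{X'}$.
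\end{proof}

\subsection{The dual complex}
A \emph{factorization of $c$} is an expression $c=t_1\cdots t_n$ with $t_i\in T$. Let $[1,c]$ be the set of all prefixes $t_1\cdots t_j$ of factorizations. The \emph{dual Artin group} has generators $[w]$ for $w\in[1,c]$, and relations $[v][w]=[vw]$ whenever $v,w,vw\in[1,c]$ and the reflection lengths add. The next statement is due to Bessis and Brady--Watt in the spherical case~\cite{Bes03,BW02} (see also~\cite{CMW04}), and to McCammond--Sulway and Paolini--Salvetti in the affine case~\cite{MS17,PS21}.

\begin{thm}\label{thm:dual}
The map $\sigma_s\mapsto[s]$ identifies $A$ with the dual Artin group. The simplicial complex $\mathcal K$ with vertex set $A$ and maximal simplices
\[
\{x,\ x[t_1],\ x[t_1t_2],\ \dots,\ x[t_1\cdots t_n]=x\delta\},
\]
where $x\in A$ and $t_1\cdots t_n$ is a factorization of $c$, is contractible.
\end{thm}

In those papers $\mathcal K$ appears as the universal cover of the interval complex. Since $\delta^{-1}[w]\delta=[c^{-1}wc]$, right multiplication by $\delta$ is an automorphism of $\mathcal K$. We also use the fact that any two factorizations of $c$ are related by \emph{Hurwitz moves} $(t_i,t_{i+1})\mapsto(t_it_{i+1}t_i,t_i)$ and their inverses~\cite{IS10}.

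Put $\mathcal O=\R[[q]]$ and $L=\mathcal O\otimes V$.

\begin{lem}\label{lem:lattice}
We have $\rho(\delta)=qc$. If $w=t_1\cdots t_j$ is a prefix of a factorization of $c$, then $qL\subseteq\rho([w])L\subseteq L$, and $\rho([w])L$ has codimension $j$ in $L$. Distinct elements $w\in[1,c]$ give distinct lattices.
\end{lem}

\begin{proof}
Let $\beta_i$ be a root of $t_i$. We claim that
\[
\langle\beta_k,\beta_i\rangle=0\text{ for }k>i,\qquad \rho([t_i])=r_{\beta_i}.
\]
This holds for $s_1\cdots s_n$. Suppose it holds for some factorization, and put $a=\langle\beta_i,\beta_{i+1}\rangle$. Then $r_{\beta_i}(\beta_{i+1})=\beta_{i+1}-a\beta_i$ and $r_{\beta_{i+1}}^{-1}(\beta_i)=\beta_i-a\beta_{i+1}$. These are the new roots produced by a Hurwitz move and by its inverse, and the vanishing conditions are preserved. The second condition is preserved because $[t_it_{i+1}t_i]=[t_i][t_{i+1}][t_i]^{-1}$, similarly for the inverse move, and $\rho$ preserves $(\cdot,\cdot)$. This proves the claim.

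Let $U$ be the span of $\beta_1,\dots,\beta_j$. Since $\langle\beta_i,\beta_i\rangle=1$, we have $\dim U=j$, and $\langle\cdot,\cdot\rangle$ is nondegenerate on $U$. For $i\le j$,
\[
\langle\beta_i,r_{\beta_1}\cdots r_{\beta_j}x\rangle=\langle\beta_i,r_{\beta_i}\cdots r_{\beta_j}x\rangle=-q\langle r_{\beta_{i+1}}\cdots r_{\beta_j}x,\beta_i\rangle=-q\langle x,\beta_i\rangle .
\]
Thus
\begin{equation}\label{eq:euler}
\langle y,\rho([w])x\rangle=-q\langle x,y\rangle\qquad(x\in V,\ y\in U).
\end{equation}
Put $U^\perp=\{x\in V\mid\langle U,x\rangle=0\}$. Then $\rho([w])L\subseteq U^\perp+qL$, and equality holds because $\det\rho([w])=(-q)^j$. So the lattice determines $U$. In turn $U$ determines $w$, by~\eqref{eq:euler} at $q=1$ and the fact that $wx-x\in U$. For $w=c$, equation~\eqref{eq:euler} gives $\rho(\delta)=-qE^{-1}E^{\mathsf T}=qc$.
\end{proof}

\begin{lem}\label{lem:constant}
Suppose that $u\in\GL_n(R)$ multiplies $(\cdot,\cdot)$ by a real constant and that $uL=L$. Then $u\in\GL(V)$, and $u$ commutes with $c$. Consequently, if $g\in A$ and $\rho(g)L$ is homothetic to $L$, then $g\in K\langle\delta\rangle$.
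\end{lem}

\begin{proof}
The matrix $G=E+qE^{\mathsf T}$ lies in $\GL_n(\mathcal O)$, and $\bar u^{\mathsf T}=\kappa\,Gu^{-1}G^{-1}$ with $\kappa\in\R$. Hence both $u$ and $\bar u$ have entries in $\R[q]$, so $u$ is constant. Then $u^{\mathsf T}Eu=\kappa E$, and $u$ commutes with $c=-E^{-1}E^{\mathsf T}$.

If $\rho(g)L=q^jL$, apply this to $u=q^{-j}\rho(g)$. We get $u=\pi(g)=c^i$ for some $i$, and so $g\delta^{-i}\in K$.
\end{proof}

\section{Flat subgroups}

Let $\mathcal X$ be the simplicial complex with vertex set $A/\langle\delta\rangle$ whose maximal simplices, called \emph{chambers}, are the images of the maximal simplices of $\mathcal K$. A chamber has $n$ vertices, distinguished by $\deg$ modulo $n$. Its faces of codimension one are \emph{panels}. Rotating a factorization $t_1\cdots t_n$ to $t_2\cdots t_n(c^{-1}t_1c)$ shows that every chamber containing $x\langle\delta\rangle$ has the form $\{x[t_1\cdots t_j]\langle\delta\rangle\mid 0\le j<n\}$.

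Let $\mathcal B$ be the Bruhat--Tits building of $\operatorname{PGL}_n(\R((q)))$; see~\cite{AB08}. Its vertices are the homothety classes of $\mathcal O$-lattices. It is a CAT$(0)$ complex of dimension $n-1$. Its apartments correspond to the decompositions of $\R((q))\otimes V$ into $n$ lines. By Lemma~\ref{lem:lattice}, the formula
\[
\Lambda(x\langle\delta\rangle)=[\rho(x)L]
\]
defines an equivariant simplicial map $\Lambda\colon\mathcal X\to\mathcal B$ which is \emph{injective on the closed star of every vertex}.

A \emph{lift} of an apartment $F$ is a set of chambers of $\mathcal X$ that $\Lambda$ maps bijectively onto the chambers of $F$, in such a way that adjacent chambers of $F$ come from adjacent chambers. By local injectivity, two lifts of $F$ with a common chamber are equal.

\begin{lem}\label{lem:apartment}
Let $H$ be flat. Then $H$ acts faithfully, as a lattice of translations, on an apartment $F_H$ of $\mathcal B$. This apartment has a lift that is invariant under a finite index subgroup of $H$.
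\end{lem}

\begin{proof}
The group $H\times\Z\cong\Z^n$ acts on $\mathcal K$ by $(h,j)x=hx\delta^{-j}$. Flatness says that the action is free on vertices. It preserves the ordering of the vertices of each simplex by $\deg$, so it is free. By Theorem~\ref{thm:dual}, the quotient is an $n$-dimensional complex homotopy equivalent to the $n$-torus. It therefore carries a nonzero $n$-cycle. Lifting the support of this cycle, we get a nonempty invariant family of $n$-simplices of $\mathcal K$, with finitely many orbits, in which every face of codimension one of a member lies in another member.

Let $\mathcal C$ be the corresponding family of chambers of $\mathcal X$. It consists of finitely many $H$-orbits. We claim that every panel of a chamber of $\mathcal C$ lies in another chamber of $\mathcal C$. Let $(x_0,\dots,x_n=x_0\delta)$ be a simplex of our family. For the panel omitting $x_i\langle\delta\rangle$ with $0<i<n$, the claim is clear. The only other $n$-simplex containing $(x_1,\dots,x_n)$ is $(x_1,\dots,x_n,x_1\delta)$, so this simplex also belongs to the family. It defines the same chamber, and has $x_n$ as an intermediate vertex. This takes care of the remaining panel.

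Let $Y\subseteq\mathcal B$ be the union of the images of the chambers in $\mathcal C$. By local injectivity, every panel of $Y$ lies in at least two chambers of $Y$. Simplicial isometries of $\mathcal B$ are semisimple~\cite{Bri99}. Applying~\cite[II.6.8 and II.6.9]{BH99} successively to the generators of $H$, we find an invariant flat $F\subseteq\mathcal B$ on which $H$ acts by translations. We may assume that the translation vectors span $F$. Since $H$ acts cocompactly on $Y$, the set $Y$ lies in a bounded neighborhood of $F$.

Let $D$ be a chamber of $Y$. In an apartment containing $D$, take a line through the interior of $D$ which has a regular direction and misses all faces of codimension two. The chambers that it crosses form a bi-infinite minimal gallery. By the property of panels above, $Y$ contains a non-stuttering gallery of the same type through $D$. This gallery is again minimal. It contains a geodesic line $\gamma$ through the interior of $D$, whose direction is the chosen one modulo the finite Weyl group.

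The line $\gamma$ stays close to $F$, so it is parallel to a line of $F$. The union of all lines parallel to a regular line is an apartment. Hence $F$ and $D$ lie in a common apartment. The direction could be chosen outside any given finite union of proper subspaces, so $\dim F=n-1$. Thus $F$ is an apartment and $D\subseteq F$. It follows that $Y=F$. Since $H$ has rank $n-1$, it acts on $F$ faithfully as a lattice. Put $F_H=F$.

Now every gallery in $F$ lifts uniquely to $\mathcal C$, once a lift of its first chamber is chosen. A closed gallery around a face of codimension two lifts into the star of a vertex, because $n\ge3$. Its lift is therefore closed. As $F$ is simply connected, all closed galleries lift to closed galleries. So each gallery-connected component of $\mathcal C$ is a lift of $F$. Each chamber of $F$ has at most one preimage in each $H$-orbit of $\mathcal C$, so there are finitely many components. A finite index subgroup of $H$ preserves each of them.
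\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
A matrix which translates an apartment is diagonal for the corresponding decomposition into lines. Its translation vector is the vector of valuations of its diagonal entries. Apply Lemma~\ref{lem:apartment}.
\end{proof}

In particular, the $n$ diagonal characters of $H$ are distinct, so $F_H$ depends only on the projective image of $\rho(H)$.

\begin{lem}\label{lem:kernel}
Let $H_0$ be a subgroup of rank $n-2$ in a flat subgroup. If $g\in K$ centralizes $H_0$, then $g\in Z(A)$.
\end{lem}

\begin{proof}
The projective image of $\langle H_0,g\rangle$ has rank $n-2$, so this group is not flat by Theorem~\ref{thm:flat}. Hence some $g^jh$, with $h\in H_0$ and $(j,h)\ne(0,1)$, is conjugate to a possibly trivial power of $\delta$. As $\rho(\delta)=qc$, all eigenvalues of $\rho(h)$ have the same valuation. By Theorem~\ref{thm:flat}, $h=1$. So $j\ne0$, and Lemma~\ref{lem:periodic} applies.
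\end{proof}

\section{Proofs of the main results}

Fix $\varphi\in\Aut(A)$. Put $\psi=\rho\circ\varphi$, and let $g_s=\pi(\varphi(\sigma_s))$ be the value of $\psi(\sigma_s)$ at $q=1$. The eigenvalues of $g_s$ are roots of unity, and
\begin{equation}\label{eq:two}
g_s\text{ has at least two distinct eigenvalues.}
\end{equation}
Otherwise $g_s$ would lie in the normal subgroup $N\le W$ consisting of the scalars in the spherical case, and of the translations in the affine case. If the generators form one conjugacy class, this gives $W=N$, which is false. If they form two classes, it makes the abelianization of $W/N$ cyclic. But $W/N$ is then $W[F_4]/\{\pm1\}$, $W[B_d]$, $W[F_4]$ or $W[G_2]$, and each of these has abelianization $C_2\times C_2$.

Call a nested set $\cN$ \emph{good} if $\varphi(H_\cN)$ is flat.

\begin{lem}\label{lem:tree}
Let $\cN$ be good, and let $\lambda_1,\dots,\lambda_n$ be the diagonal characters of $\psi$ on $H_\cN$. There is a tree with vertex set $\{1,\dots,n\}$ and edges $e_X$, $X\in\cN$, with the following property. The function $i\mapsto\lambda_i(z_X)$ is constant on each side of $e_X$, and its two values have different valuations.
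\end{lem}

\begin{proof}
Let $X\in\cN$, let $X'$ be its flip, and put $H_0=\langle z_Y\mid Y\in\cN,\ Y\ne X\rangle$. Suppose that the $\lambda_i$ are pairwise distinct on $H_0$. Since $z_{X'}$ centralizes $H_0$, the matrix $\psi(z_{X'})$ is then diagonal. So $\varphi([z_X,z_{X'}])$ lies in $K$ and centralizes $\varphi(H_0)$. By Lemma~\ref{lem:kernel} it is central. It has degree $0$, so it is trivial. This contradicts Lemma~\ref{lem:tubes}(3).

Hence we can choose a pair $e_X=\{i,j\}$ with $\lambda_i=\lambda_j$ on $H_0$. By Theorem~\ref{thm:flat}, the valuation of $\lambda_i/\lambda_j$ is a nonzero homomorphism $H_\cN\to\Z$. It vanishes on every $z_Y$ except $z_X$. These $n-1$ homomorphisms are linearly independent, so the edges $e_X$ form a tree. The function $i\mapsto\lambda_i(z_X)$ is constant along every edge other than $e_X$.
\end{proof}

To show that all nested sets are good, we need a fact about affine Coxeter groups.

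\begin{lem}\label{lem:axis}
Let $\Gamma$ be affine. Suppose that $g\in W$ and that $g^a$ is conjugate to $c^b$, where $0<|b|\le|a|$. Then $|a|=|b|$, and no involution of $W$ commutes with $g$.
\end{lem}

\begin{proof}
Let $\ell$ be the word length on $W$. Then $\lim_j\ell(g^j)/j\le n|b/a|$. Consider the action of $W$ on Euclidean space, and let $\gamma$ be any axis of $g$. Choose $p\in\gamma$ so that every wall through $p$ contains $\gamma$. After conjugating, we may assume that $p$ lies in the closed fundamental alcove $D$. The pointwise stabilizer of $\gamma$ is then a finite standard parabolic subgroup $W_I$, normalized by $g$.

Choose $x\in W_Ig$ so that no wall of $W_I$ separates $D$ from $xD$. Then $x$ permutes the roots $\alpha_s$ with $s\in I$. The walls separating $D$ from $x^jD$ are those that cross the segment $[p,x^jp]$ transversally. Hence $\ell(x^j)=j\ell(x)$ for $j\ge1$. Since $x^j\in W_Ig^j$, we get $\ell(x)\le n|b/a|$.

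The element $x$ has infinite order, so it involves all $n$ generators. Therefore $|a|=|b|$ and $x$ is a Coxeter element. A vector of $V$ fixed by a Coxeter element is fixed by $W$, so it is zero or involves every simple root. Since $x$ fixes $\sum_{s\in I}\alpha_s$ and $I\ne S$, we conclude that $I=\emptyset$.

Thus every axis of $g$ has trivial pointwise stabilizer. If an involution commuted with $g$, its fixed affine subspace would be $g$-invariant, and would contain an axis of $g$.
\end{proof}

For a leaf $s$, a \emph{chain from $s$} is a sequence $\{s\}=X_1\subset X_2\subset\dots\subset X_n=S$ of connected subsets with $|X_k|=k$. Its first $n-1$ terms form a nested set.

\begin{lem}\label{lem:good}
Every nested set is good.
\end{lem}

\begin{proof}
In the spherical case this follows from Lemma~\ref{lem:tubes}(1), because $\varphi$ preserves $Z(A)$ and $\delta$ has a central power.

Let $\Gamma$ be affine, and put $y=\varphi^{-1}(\delta)$. If $\cN$ is not good, then $H_\cN$ contains a conjugate of a nontrivial power of $y$. We claim that every leaf $s$ satisfies one of the following conditions:
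\begin{enumerate}
\item[(a)] some good nested set contains $\{s\}$;
\item[(b)] $\varphi(\sigma_s)^a$ is conjugate to $\delta^b$ for some $a,b\ne0$.
\end{enumerate}

Suppose that (a) fails. Take a chain from $s$, and let $h$ be a conjugate of a nontrivial power of $y$ in the corresponding abelian group. Then $\supp h=X_k$ for some $k<n$. If $k=1$, we have (b).

Suppose that $k\ge2$. Removing the neighbor of $s$ from $X_{k+1}$ leaves components of size less than $k$, one of which is $\{s\}$. Extend these components, together with $X_{k+1},\dots,X_{n-1}$, to a nested set $\cN'$. It has no member of size $k$. It contains $\{s\}$, so it is not good. Hence some $h'\in H_{\cN'}$ has a nontrivial power conjugate to a power of $h$. By Lemma~\ref{lem:tubes}(2), $\supp h'$ is connected of size $k$. This is a contradiction, and the claim follows.

If (a) holds, then $g_s$ is an involution. Indeed, by Lemma~\ref{lem:tree}, the minimal polynomial of $\psi(\sigma_s)$ is quadratic. Its coefficients lie in the principal ideal domain $R$, so $g_s$ satisfies a real quadratic equation. One eigenvalue of $g_s$ is $1$, since $W$ fixes a nonzero vector of $V$. By~\eqref{eq:two}, the other is $-1$.

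Now suppose that (b) holds. The image of $\varphi(\sigma_s)$ in $A^{\rm ab}$ is primitive, so $|b|\le|a|$, and Lemma~\ref{lem:axis} applies to $g_s$. If there is one class of generators, then $|a|=n|b|$, contradicting that lemma. If there are two classes, let $s'$ be a leaf in the other class. The images of $\varphi(\sigma_s)$ and $\varphi(\sigma_{s'})$ in $A^{\rm ab}$ are independent, so $s'$ does not satisfy (b). Then $g_{s'}$ is an involution. It commutes with $g_s$, since distinct leaves are not adjacent. This again contradicts Lemma~\ref{lem:axis}.

Thus all the $g_s$ are involutions, and $\varphi(P)\subseteq P$. So $\pi(\varphi(H_\cN))$ is finite for every $\cN$. As $c$ has infinite order, $\cN$ is good.
\end{proof}

\begin{lem}\label{lem:reflection}
For every $s\in S$, the matrix $\psi(\sigma_s)$ is diagonalizable with eigenspaces of dimensions $n-1$ and $1$. The corresponding eigenvalues are $\chi_s$ and $-\chi_sq^{k_s}$, where $\chi_s\in\pm q^{\Z}$ and $k_s\in\Z\setminus\{0\}$.
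\end{lem}

\begin{proof}
We may assume that $s$ is a leaf. By Lemmas~\ref{lem:tree} and~\ref{lem:good}, $\psi(\sigma_s)$ is diagonalizable with two eigenspaces $V^+$ and $V^-$. Let $X\ne\{s\}$ be a tube compatible with $\{s\}$. The edge $e_X$ lies on one side of $e_{\{s\}}$, so $\psi(z_X)$ is non-scalar on exactly one of the spaces $V^\pm$. We color $X$ by the corresponding sign. A nested set containing $\{s\}$ has $\dim V^\pm-1$ members of color $\pm$. Hence flips that retain $\{s\}$ preserve colors.

We use the following flip. Let $X$ be a tube, and let $e\notin X$ be adjacent to $b\in X$. Take a nested set containing $X$, the components of $X\setminus\{b\}$, and also $X\cup\{e\}$ unless this set is $S$. Since $\Gamma$ is a tree, the flip of $X$ is $\{e\}$.

Take a chain from $s$. For $2\le k<n$, this flip shows that $X_k$ has the color of $\{e\}$ for every $e\notin X_k$ adjacent to $X_k$. For $2\le k\le n-2$, write $X_{k+1}=X_k\cup\{b\}$ and $X_{k+2}=X_{k+1}\cup\{e\}$. Then $X_k$ has the color of $\{b\}$, and $X_{k+1}$ has the color of $\{e\}$. Either $e$ is adjacent to $X_k$, or $e$ is adjacent to $b$, in which case $\{b\}$ flips to $\{e\}$. In both cases $X_k$ and $X_{k+1}$ have the same color. So $X_2,\dots,X_{n-1}$ all have the same color, and the dimensions are $n-1$ and $1$.

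The two eigenvalues have different multiplicities, so they lie in $\R(q)$. They and their inverses are integral over $R$, so they are units of $R$. Their values at $q=1$ are roots of unity, distinct by~\eqref{eq:two}. Their valuations differ by Lemma~\ref{lem:tree}. This gives the stated form.
\end{proof}

The numbers $\chi_s$ and $k_s$ depend only on the conjugacy class of $\sigma_s$. In particular, the $\chi_s$ define a character $\chi$ of $A$. Replacing $\varphi$ by $\varphi\circ\iota$ changes the signs of all the $k_s$.

\begin{lem}\label{lem:parameters}
After replacing $\varphi$ by $\varphi\circ\iota$ if necessary, all $k_s$ equal $1$. In that case $\psi(g)=\chi(g)\,u\rho(g)u^{-1}$ for some $u\in\GL_n(\R(q))$ and all $g\in A$.
\end{lem}

\begin{proof}
Put $r=\chi^{-1}\psi$ and $r_s=r(\sigma_s)$, and let $e_s$ span the image of $r_s-1$. Since $r$ is absolutely irreducible, the $e_s$ form a basis. Write $r_s(e_t)=e_t-G_{st}e_s$. Then $G_{ss}=1+q^{k_s}$, and $G_{st}=0$ if $s\ne t$ commute. For an edge $\{s,t\}$, the product $b_{st}=G_{st}G_{ts}$ is nonzero by~\eqref{eq:irr}.

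On the plane spanned by $e_s$ and $e_t$, the map $r_sr_t$ has trace $b_{st}-q^{k_s}-q^{k_t}$ and determinant $q^{k_s+k_t}$. It acts trivially modulo this plane, so $b_{st}\in R$. As $\Gamma$ is a tree, we can rescale the basis so that $\{G_{st},G_{ts}\}=\{-1,-b_{st}\}$ on each edge, in a prescribed order. Thus $r$ is isomorphic to a model over $R$ that depends only on the $k_s$ and the $b_{st}$.

Put $m=m_{st}$. The map $(r_sr_t)^m$ commutes with $r_s$ and $r_t$, so it is scalar on the plane, whereas $r_sr_t$ is not. Hence
\[
b_{st}=q^{k_s}+q^{k_t}+2q^{(k_s+k_t)/2}\cos\theta_{st},\qquad 0<\theta_{st}<\pi .
\]
At $q=1$ the maps $r_s$ and $r_t$ are involutions satisfying the braid relation, so $m\theta_{st}\in2\pi\Z$. Therefore $\theta_{st}=2\pi/m$, or else $m\in\{5,6\}$ and $\theta_{st}=4\pi/m$.

Let $\mathcal E\subset\mathbb C^*$ be the set of values of $q$ at which $\rho$ is reducible. By~\eqref{eq:irr}, it is the set of eigenvalues of $c$. The representations $\rho$ and $\psi$ have the same image, and irreducibility depends only on the character. So~\eqref{eq:irr} gives
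\begin{equation}\label{eq:zeros}
\mathcal E=\Bigl\{q\in\mathbb C^*\Bigm| \det G\cdot\prod_{\{s,t\}}b_{st}=0\Bigr\},
\end{equation}
where the product is over the edges of $\Gamma$.

We first show that all the $k_s$ are equal. This needs proof only when there are two classes. Let $k$ and $l$ be the two exponents, with $k$ belonging to a largest class. Suppose that $j=k-l\ne0$. If $\Gamma$ has an edge labeled $4$, then $b_{st}=q^k+q^l$ on this edge, so $\mathcal E$ contains all solutions of $q^j=-1$. In particular, it contains a root of unity of order $2|j|$.
\begin{itemize}
\item In type $F_4$, the set $\mathcal E$ consists of the four primitive $12$th roots of unity. So $|j|=6$. But then $q^j=-1$ has six solutions, which is too many.

\item In type $\wt F_4$, we have $\det G=(1-q^{k+l})(1-q^{2k+l})$, and the elements of $\mathcal E$ have order at most $3$. So $|j|=1$. Since $k,l\ne0$, this gives $|2k+l|\ge4$, contradicting~\eqref{eq:zeros}.

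\item In type $\wt B_d$, we have $\det G=(1-q^{2k})(1-q^{(d-1)k-j})$, and the elements of $\mathcal E$ have order at most $d-1$. We may assume that $k>0$. From $2|j|\le d-1$ and $(d-1)k-j\le d-1$ we get $k=1$ and $j>0$. Let $X$ be the tube of size $j$ containing the leaf at the edge labeled $4$. Then $\sum_{s\in X}k_s=(j-1)+l=0$. The map $r(z_X)$ is scalar on the span of the $e_s$ with $s\in X$, and trivial on the quotient. Its determinant has valuation $0$, hence so do all its eigenvalues. This contradicts Lemma~\ref{lem:tree}.

\item In type $\wt G_2$, we have $\mathcal E=\{\pm1\}$. On the edge labeled $6$ we have $b_{st}=q^l(q^j\pm q^{j/2}+1)$, with $j$ even because $b_{st}\in R$. This has a non-real zero, contradicting~\eqref{eq:zeros}.
\end{itemize}

So all the $k_s$ equal some $k$, and we may assume that $k>0$. Let $\mathcal E'$ be the zero set of $\det G$, regarded as a polynomial in $q^k$. Then~\eqref{eq:zeros} reads $\mathcal E=\{q\mid q^k\in\mathcal E'\}$.

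Suppose that some $\theta_{st}$ equals $4\pi/m$, and write $\zeta_N=e^{2\pi i/N}$. The two sets are then as follows:
\[
\begin{array}{c|ccc}
 & H_3 & H_4 & \wt G_2\\ \hline
\mathcal E & -1,\ \zeta_{10}^{\pm1} & \zeta_{30}^{\pm1},\ \zeta_{30}^{\pm11} & \pm1\\[2pt]
\mathcal E' & -1,\ \zeta_{10}^{\pm3} & \zeta_{30}^{\pm7},\ \zeta_{30}^{\pm13} & -1,\ \pm i
\end{array}
\]
In each case $|\mathcal E'|\ge|\mathcal E|$ and $\mathcal E'\ne\mathcal E$, which is impossible. Thus $\theta_{st}=2\pi/m_{st}$ for all edges. Then $\mathcal E'=\mathcal E$, and so $k=1$. Now $r$ and $\rho$ have the same model.
\end{proof}

\begin{lem}\label{lem:normalize}
After composing $\varphi$ with inner automorphisms, a graph automorphism and possibly $\iota$, we have $\varphi(g)\in gK$ for all $g\in A$.
\end{lem}

\begin{proof}
Let $u$ be as in Lemma~\ref{lem:parameters}. We first show that, after scaling, $u\in\GL_n(R)$. Put $M=R\otimes V$. The module $uM$ is $\rho(A)$-invariant, so the fractional ideals $I_s=(\alpha_s,uM)$ satisfy $I_s\alpha_s\subseteq uM$. For adjacent $s,t$ the number $(\alpha_t,\alpha_s)$ is a unit, so $I_s\subseteq I_t$. Hence all the $I_s$ are equal, and we scale $u$ so that they equal $R$. Then $M\subseteq uM$, and $\rho(A)$ acts trivially on $uM/M$.

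Suppose that $uM\ne M$. Then $M/u^{-1}M$ is a nonzero quotient of $M$ on which $A$ acts by scalars. So some complex specialization of $\rho$ has an invariant hyperplane $\ker f$. If $f(\alpha_s)\ne0$, then $f$ is proportional to $(\alpha_s,\cdot)$. Hence, for $t\ne s$, we have $f(\alpha_t)\ne0$ exactly when $t$ is adjacent to $s$. Since $\Gamma$ is connected, this forces $\Gamma$ to be complete, which it is not. So $u\in\GL_n(R)$.

Since $\chi\bar\chi=1$, the form $(ux,uy)$ is $\rho(A)$-invariant. By absolute irreducibility it equals $\kappa(x,y)$ for some $\kappa\in\R(q)$. Taking determinants shows that $\kappa\in\R$.

Let $u_1$ be the value of $u$ at $q=1$, so that $u_1su_1^{-1}=\chi_s(1)g_s$. We claim that $u_1$ normalizes $W$. In the affine case, $W$ has a unique invariant line in $V$ and fixes it pointwise. This line is preserved by $u_1$, so $\chi_s(1)=1$. In the spherical case, the claim is clear if $-1\in W$ or if all $\chi_s(1)=1$. Otherwise $\Gamma$ is $A_n$, $E_6$, or $D_n$ with $n$ odd, and $-g_s$ is a reflection. The $g_s$ are conjugate and generate $W$, so $\det g_s=-1$, and $n$ is even. But in $W[A_n]$ with $n\ge4$, and in $W[E_6]$, the $(-1)$-eigenspace of an involution has dimension at most $n-2$. This proves the claim.

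Thus $u_1$ permutes the reflecting hyperplanes in $V^*$. Up to sign it permutes the chambers of the Tits cone, so $u_1Su_1^{-1}=wSw^{-1}$ for some $w\in W$. Precomposing $\varphi$ with a graph automorphism keeps all $k_s$ equal to $1$. We may therefore assume that $u_1su_1^{-1}=wsw^{-1}$ for all $s$, so that $u_1\in\R^*W$. This condition is preserved when we compose $\varphi$ with an inner automorphism, which multiplies $u$ by an element of $\rho(A)$.

Let $H=H_\cN$ for some $\cN$. Both $H$ and $\varphi(H)$ are flat, and $uF_H=F_{\varphi(H)}$. Both apartments lie in $\Lambda(\mathcal X)$, by Lemma~\ref{lem:apartment}. So $[u\rho(x)L]=[\rho(y)L]$ for some $x,y\in A$, and hence
\[
[uL]=[\rho(\varphi(x)^{-1}y)L].
\]
After composing with an inner automorphism and scaling $u$ by a power of $q$, we have $uL=L$. By Lemma~\ref{lem:constant}, $u=u_1$ commutes with $c$. So $u$ is a scalar multiple of some $c^j$, and thus of $\rho(\delta^j)$. One more inner automorphism makes $u$ scalar.
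\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:normalize}, we may assume that $\varphi(g)\in gK$ for all $g$. Fix a nested set $\cN$ and put $H=H_\cN$. The groups $H$ and $\varphi(H)$ have the same apartment $F$. By Lemma~\ref{lem:apartment}, there are lifts $\mathcal F$ and $\mathcal F'$ of $F$, and a finite index subgroup $H'\le H$, such that $H'$ preserves $\mathcal F$ and $\varphi(H')$ preserves $\mathcal F'$.

Choose chambers $D\in\mathcal F$ and $D'\in\mathcal F'$ with the same image. By Lemma~\ref{lem:constant}, two vertices of $\mathcal X$ with the same image lie in one $K$-orbit. So there is $k\in K$ such that $kD'$ and $D$ share a vertex. Local injectivity gives $kD'=D$, and therefore $k\mathcal F'=\mathcal F$. After composing $\varphi$ with conjugation by $k$, we may assume that $\varphi(H')$ preserves $\mathcal F$.

For $h\in H'$, the element $h^{-1}\varphi(h)\in K$ preserves $\mathcal F$ and acts trivially on $F$. So it fixes the vertices of $D$, and is conjugate to a power of $\delta$. By Lemma~\ref{lem:periodic} it is central. Thus $H'$ is contained in the subgroup
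\[
A_0=\{g\in A\mid\varphi(g)\in gZ(A)\}.
\]

Suppose that $H_0\le A_0$ is a subgroup of rank $n-2$ in a flat subgroup, and that $g$ centralizes $H_0$. Then $\varphi(g)$ centralizes $\varphi(H_0)$, and hence $H_0$. Lemma~\ref{lem:kernel}, applied to $g^{-1}\varphi(g)$, shows that $g\in A_0$. This first gives $H_\cN\le A_0$, and then $H_{\cN'}\le A_0$ for every $\cN'$ obtained from $\cN$ by a flip. Flips connect all nested sets, so $A_0$ contains every $\sigma_s$.

We have shown that $\varphi(\sigma_s)\in\sigma_sZ(A)$ for all $s$. In the affine case this means that $\varphi$ is the identity. In the spherical case, let $z$ be the positive generator of $Z(A)$, so that $\deg z>2$. If $\Gamma\ne F_4$, all generators are conjugate, and $\varphi(\sigma_s)=\sigma_sz^j$ with $j$ independent of $s$. Then $1+j\deg z=\pm1$, so $j=0$. If $\Gamma=F_4$, then $\varphi$ multiplies the two classes of generators by $\Delta^i$ and $\Delta^j$. As $\varphi(\Delta)=\Delta^{1+12(i+j)}$ generates the center, we get $j=-i$ and $\varphi=\tau^i$.
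\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:out}]
The automorphism $\iota$ commutes with the graph automorphisms. It reverses $\deg$, whereas inner and graph automorphisms preserve $\deg$. In (1), the only nontrivial graph automorphism occurs in type $E_6$, and it is conjugation by $\Delta$. In (3), no nontrivial graph automorphism is inner on $W$, since $W$ acts simply transitively on alcoves.

In (2), the graph automorphism conjugates $\tau$ to $\tau^{-1}$, and $\iota$ commutes with $\tau$. So $\Out(A[F_4])$ is a quotient of $D_\infty\times C_2$. The resulting action of $D_\infty\times C_2$ on $A^{\rm ab}=\Z^2$ is faithful.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pure}]
The first assertion is part of Theorem~\ref{thm:main}. Inner automorphisms, graph automorphisms and $\iota$ all preserve the normal closure $P$ of the elements $\sigma_s^2$.
\end{proof}

\section{Open questions}

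\subsection{Finite index subgroups}
Theorem~\ref{thm:flat} applies equally well to flat subgroups of finite index subgroups of $A$. The proof of Lemma~\ref{lem:parameters}, however, uses the braid relations.

\begin{quest}
Let $\Gamma$ be $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$. Does $A/Z(A)$ have finite index in its abstract commensurator?
\end{quest}

\subsection{Other Coxeter graphs}
Our proof depends on having abelian subgroups whose rank equals the dimension of $\mathcal B$. For a general Coxeter graph, the nested sets of spherical tubes are too small to provide them.

\begin{quest}
Let $\Gamma$ be a connected Coxeter graph with no label $\infty$ which is neither spherical nor affine. Is $\Out(A[\Gamma])$ generated by the graph automorphisms and $\iota$?
\end{quest}

\end{document}
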